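\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\oc}{\mathcal{O}_{\mathbb{C}_p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\pHT}{\pi_{\mathrm{HT}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
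\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{A $p$-adic Weyl law for Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $g\geq 1$. We prove that the number of $U_p$-slopes at most $h$ on overconvergent Siegel cusp forms of genus $g$ and scalar weight $\kappa$ is asymptotic to an explicit multiple of $h^{g(g+1)/2}$, for all $\kappa$ outside a set of Hausdorff dimension zero. For every $p$, including $p=2$, we also determine the limiting distribution of the slopes of classical Siegel cusp forms with a fixed, sufficiently ramified nebentypus. It is the law of the trace of a random real symmetric matrix between $0$ and $1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, an integer $g\geq 1$ and an integer $N\geq 3$ prime to $p$, and put $d=g(g+1)/2$. We write $v$ for the valuation of $\bC_p$ with $v(p)=1$, and $|\cdot|=p^{-v}$. A weight is a continuous character $\kappa:\bZ_p^\times\to\bC_p^\times$, and an integer $k$ is identified with the weight $a\mapsto a^k$. For odd $p$, the coordinate $T(\kappa)=\kappa(1+p)-1$ identifies the space $\cW$ of weights with $p-1$ open unit discs. All Siegel modular forms below have genus $g$, scalar weight and principal tame level $N$.

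The theory of canonical subgroups (\cite{AM}, \cite{Fa}, and \cite{Ha} for $p=2$) serves to make $U_p$ a compact operator on overconvergent Siegel modular forms, and to let these forms vary with the weight \cite{AIP}. The first question about a compact operator is how fast its eigenvalues decay. For $g=1$, Wan \cite{Wan} bounded the Newton polygon of $U_p$ from below, and an analogue of Weyl's law is proposed in Calegari's lectures \cite{Cal}. Much finer information is now available in that case, near the boundary of $\cW$ by Liu--Wan--Xiao \cite{LWX}, and in the cases of the ghost conjecture \cite{BP} proved by Liu--Truong--Xiao--Zhao \cite{LTXZ}. These works use the fact that classical forms occupy an initial segment of the Newton polygon, which one does not expect in higher rank. There, the closest result known to us is due to Ye \cite{Ye}. She found the order of growth of the Newton polygon for definite unitary groups near the boundary, with different constants in the upper and the lower bound. In this paper we find the exact asymptotics for Siegel modular forms of any genus.

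Let $\sum_{n\geq 0}c_n(\kappa)X^n$ be the Fredholm determinant of $U_p$ on overconvergent cusp forms of weight $\kappa$ (see Section \ref{review}). Let $\lambda_1(\kappa)\leq\lambda_2(\kappa)\leq\cdots$ be its slopes, that is, the valuations of the eigenvalues, counted with multiplicity. Put
\[
\delta=|\GSp_{2g}(\bZ/N\bZ)|\prod_{i=1}^g\frac{(p^i+1)\,|\zeta(1-2i)|}{2},\qquad
H(n)=\frac{d}{d+1}\Bigl(\frac{d!}{\delta}\Bigr)^{1/d}n^{1+1/d}.
\]
For odd $p$ we also put
\[
\tau(\kappa)=\frac{p-1}{p}\int_{\bZ_p}v(T(\kappa)-pa)\,da\in(0,1],
\]
where all Haar measures have total mass one. Thus $\tau(\kappa)=1$ if $T(\kappa)\in p\bZ_p$, and $\tau(\kappa)=(1-1/p)v(T(\kappa))$ if $v(T(\kappa))<1$. Our main theorem reads as follows.

\begin{thm}\label{main}
Suppose that $p$ is odd.
\begin{enumerate}
\item\label{main-lower} For every $\kappa\in\cW$ we have $v(c_n(\kappa))\geq\tau(\kappa)H(n)-O(n)$.
\item\label{main-weyl} For every $\kappa\in\cW$ outside a subset of Hausdorff dimension zero, we have $\lambda_n(\kappa)\sim\tau(\kappa)(d!\,n/\delta)^{1/d}$. Equivalently,
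\[
\#\{n\mid\lambda_n(\kappa)\leq h\}\sim\frac{\delta}{d!}\Bigl(\frac{h}{\tau(\kappa)}\Bigr)^{d}\qquad(h\to\infty).
\]
\item\label{main-int} For every $\epsilon>0$ there is $n_0$ such that all positive integers $k$ outside a set of upper density at most $\epsilon$ satisfy
\[
\bigl|\lambda_n(k)(d!\,n/\delta)^{-1/d}-1\bigr|\leq\epsilon\qquad(n_0\leq n\leq k^{1/4}).
\]
\end{enumerate}
\end{thm}

In particular, the law (\ref{main-weyl}) holds for almost all weights with values in any given finite extension of $\bQ_p$. Near the boundary it says that the slopes are asymptotically proportional to $v(T(\kappa))$, as in the halo theorem of \cite{LWX}. We deduce it from the following result on classical forms, in which $p$ is arbitrary.

\begin{thm}\label{classical}
Let $\chi$ be a character of $\bZ_p^\times$ of conductor $p^c$, where $c\geq 2$, and $c\geq 4$ if $p=2$. Let $\alpha$ run through the non-zero eigenvalues of $U_p$ on $S_k(\Gamma_0(p^c),\chi)$, with multiplicity. As $k\to\infty$, the numbers $v(\alpha)/k$ become equidistributed for the law of $\tr(Y)$, where $Y$ is uniformly distributed among the real symmetric $g\times g$ matrices with $0\leq Y\leq 1$.
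\end{thm}

For $g=2$ the limiting density is $\frac32\min(y,2-y)^2$ on $[0,2]$. We do not prove the Weyl law at any prescribed weight, nor for $p=2$ (see Remark \ref{two}).

The proof runs as follows. The Hodge--Tate period map gives norms on the space of classical forms, and we compute their relative positions in Section \ref{norms}. With the nebentypus $\chi$, this shows that the orbit of one such norm under $U_p$ is an almost straight line in the building. That alone does not determine the slopes, because the eigenvectors of $U_p$ could be extremely far from orthogonal. In Section \ref{cong} we exclude this by an archimedean argument: Rankin--Selberg theory and the product formula bound the congruences between eigenforms. Theorem \ref{classical} follows. Finally, Theorem \ref{classical} at conductor $p^2$ and a lower bound at integral weights are compatible only if the zeros of suitable $c_n$ equidistribute on $p\bZ_p$, and this gives Theorem \ref{main}.

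The use of weights of conductor $p^2$ to pin down a Newton polygon comes from \cite{LWX}. Relative spectra of graded norms are studied in general in \cite{CM} and \cite{BE}, and the use of Rankin--Selberg $L$-functions to separate a family of automorphic forms follows \cite{DK} and \cite{Br}.

\section{Overconvergent Siegel modular forms}\label{review}

Let $G=\GSp_{2g}$, and write $a_\gamma,b_\gamma,c_\gamma,d_\gamma$ for the $g\times g$ blocks of $\gamma\in G$. Let $L$ be the lattice of symmetric $g\times g$ matrices over $\bZ_p$, and put
\[
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad
\bar u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
t=\begin{pmatrix}p&0\\0&1\end{pmatrix}.
\]
The subgroup $\Gamma_0(p^c)\subseteq G(\bZ_p)$ is defined by $c_\gamma\equiv0\bmod p^c$. We regard a character $\chi$ modulo $p^c$ as the character $\gamma\mapsto\chi(\det d_\gamma)$ of this group.

For a compact open subgroup $K\subseteq G(\bQ_p)$, let $X_K$ be the minimal compactification over $\bC_p$ of the adelic Siegel variety of level $K$ at $p$ and tame level $N$. It is normal and projective of dimension $d$, and its Hodge line bundle $\omega$ is ample. We write $M_k(K)=H^0(X_K,\omega^k)$, and $S_k(K)$ for the cusp forms. For a character $\chi$ of $K$ of finite order, $M_k(K,\chi)$ and $S_k(K,\chi)$ consist of the forms of level $\ker\chi$ with $\gamma f=\chi(\gamma)^{-1}f$ for $\gamma\in K$. We identify Tate modules with row vectors, on which $G(\bQ_p)$ acts from the right. Then
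\[
U=U_p=p^{-d}\sum_{b\in L/pL}u(b)t.
\]

Let $\Fl$ be the Grassmannian of Lagrangian row spaces of $g\times 2g$ matrices $(Z_1\ Z_2)$, and put $R=\bigoplus_k R_k=\bigoplus_k H^0(\Fl,\cO(k))$. For $J\subseteq\{1,\ldots,g\}$, let $x_J\in R_1$ be the minor formed by the columns of $Z_1$ in $J$ and the columns of $Z_2$ not in $J$. Put $x=x_\emptyset$ and $z=Z_2^{-1}Z_1$. The symmetric matrix $z$ is a coordinate on $\{x\neq0\}$, and
\[
z\cdot\gamma=(zb_\gamma+d_\gamma)^{-1}(za_\gamma+c_\gamma),\qquad
\gamma x=\det(zb_\gamma+d_\gamma)x,\qquad tx_J=p^{|J|}x_J.
\]
Let $B_s\subseteq\Fl$ be the ball $|z|\leq p^{-s}$.

By \cite[Theorem 4.1.1]{Sch}, there is a perfectoid space $X_\infty\sim\varprojlim X_K$ with a map $\pHT:X_\infty\to\Fl$ and an isomorphism $\omega\simeq\pHT^*\cO(1)$. Both are $G(\bQ_p)$-equivariant and compatible with Hecke correspondences away from $p$. For $s\in\bZ$ and a section $f$ of $\omega^k$, we put
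\[
|f|_s=\frac{|f|}{\max_J(p^{s|J|}|x_J|)^k},\qquad\|f\|_s=\sup_{X_\infty}|f|_s.
\]
The $x_J$ have no common zero on $\Fl$, even in characteristic $p$. Hence $|\cdot|_0$ is $G(\bZ_p)$-invariant, $|\cdot|_s$ is invariant under $t^{-s}G(\bZ_p)t^s$, and $\pHT^{-1}(B_s)=\{|x|_s=1\}$. In particular, $\Gamma_0(p^c)$ preserves $|\cdot|_s$ for $0\leq s\leq c$. We have
\begin{equation}\label{shift}
\|tf\|_s=\|f\|_{s+1},\qquad p^{-gk}\|f\|_s\leq\|f\|_{s+1}\leq\|f\|_s.
\end{equation}
We need two further results of Scholze.

\begin{thm}\label{scholze}
\begin{enumerate}
\item The space $\pHT^{-1}(B_0)$ is the inverse image of an affinoid of $X_K$ for small $K$, and the functions of finite level on it are dense.
\item There exist $K$, $e\geq1$ and $f\in M_e(K)$ with $\|f-x^e\|_0\leq p^{-1}$.
\end{enumerate}
\end{thm}

The first is part of \cite[Theorem 4.1.1]{Sch}. For the second, the proof of \cite[Theorem 4.3.1]{Sch} gives a formal model of some $X_K$ and an ample model of $\omega$ defining $|\cdot|_0$, of which $x$ modulo $p$ is a section. A large power of this section lifts by Serre vanishing.

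We define overconvergent forms as in \cite{CHJ} and \cite{DRW}. For $m\geq1$ put $V_m=\pHT^{-1}(pL+B_m)$. These $\Gamma_0(p)$-stable sets come from affinoids at finite level. They give the strict neighborhoods of the locus in $X_{\Gamma_0(p)}$ where the abelian variety is ordinary and the level subgroup is the canonical one. Note that $V_{m-1}u(b)t\subseteq V_m$ for $b\in L$.

Let $\cU$ be a closed disc of weights. Take $m\geq2$ such that its universal character $\kappa$ extends analytically to $\bZ_p^\times(1+p^{m-1}\oc)$. Choose a section $\tilde x$ of $\omega$ on $\pHT^{-1}(B_0)$ with $|\tilde x/x-1|\leq p^{-m}$, of some level $K$ normal in $\Gamma_0(p)$. For $\gamma$ in $\Gamma_0(p)$ or $\Gamma_0(p)t\Gamma_0(p)$, put
\[
\gamma*F=\kappa(\gamma\tilde x/\tilde x)\,\gamma F.
\]
Let $S_{\cU,m}$ be the space of functions of finite level on $V_m\times\cU$ which vanish on the boundary and are $*$-invariant under $\Gamma_0(p)$. Changing $\tilde x$ to $\tilde x'$ multiplies these functions by $\kappa(\tilde x/\tilde x')$. They all have level $K$, so $S_{\cU,m}$ is a direct summand of an orthonormalizable Banach module, and its formation commutes with specialization of the weight.

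The operator $U=p^{-d}\sum_b(u(b)t)*$ maps $S_{\cU,m}$ to $S_{\cU,m-1}$. It is therefore compact, and its Fredholm determinant does not depend on $m$ (see \cite{Bu}). This defines the analytic functions $c_n$ on the weight space. At each weight $U$ has norm at most $p^d$, so
\begin{equation}\label{bounded}
v(c_n(\kappa))\geq-dn.
\end{equation}

For the rest of this section, let $\chi$ be as in Theorem \ref{classical}.

\begin{lem}\label{embed}
The space $S_k(\Gamma_0(p^c),\chi)$ embeds $U$-equivariantly into the space of overconvergent cusp forms of weight $a\mapsto\chi(a)a^k$.
\end{lem}
\begin{proof}
Take $m>c$. The set $V_m$ is the disjoint union of the translates of $W=\pHT^{-1}(p^cL+B_m)$ by $\Gamma_0(p^c)\backslash\Gamma_0(p)$, and $Wu(b)t\subseteq W$. Hence restriction identifies overconvergent cusp forms, $U$-equivariantly, with the $\Gamma_0(p^c)$-invariant cuspidal functions on $W$. If $f$ is classical, then $f/\tilde x^k$ is such a function. The map is injective, since $W$ contains ordinary points above each component of $X_{\Gamma_0(p^c)}$.
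\end{proof}

Let $L^\vee$ be the dual of $L$ for the pairing $\tr(yb)$. Thus $L^\vee=L$ for odd $p$, and $L\subseteq L^\vee\subseteq\frac12L$ for $p=2$. Put $K_\chi=\Gamma_0(p^c)\bar u(p^cL^\vee)$. For $y\in p^{c-1}L^\vee$ and $b\in L$, we have
\begin{equation}\label{comm}
\bar u(y)u(b)=u(b')\begin{pmatrix}(1+by)^{-1}&0\\0&1+yb\end{pmatrix}\bar u(y'),
\end{equation}
with $b'=b(1+yb)^{-1}$ and $y'=(1+yb)^{-1}y$. Our assumption on $c$ gives
\[
b'\equiv b\bmod pL,\quad y'\equiv y\bmod p^cL,\quad\det(1+yb)\equiv1+\tr(yb)\bmod p^c.
\]
It follows that $K_\chi$ is a group, and that $\gamma\mapsto\chi(\det d_\gamma)$ is a character of it. This group preserves $|\cdot|_s$ for $s=0,1,2$.

\begin{lem}\label{wild}
The operator $U$ maps $S_k(\Gamma_0(p^c),\chi)$ into the subspace $S_k(K_\chi,\chi)$. On this subspace it is invertible and semisimple, and
\[
\|f\|_{s+1}\leq\|Uf\|_s\leq p^d\|f\|_{s+1}\qquad(s=0,1).
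\]
\end{lem}
\begin{proof}
By (\ref{comm}) we have
\[
\bar u(y)u(b)tf=\chi(1+\tr(yb))^{-1}u(b)tf
\]
if $f\in S_k(\Gamma_0(p^c),\chi)$ and $y\in p^cL^\vee$. This gives the first assertion. If $f\in S_k(K_\chi,\chi)$, the same formula holds for all $y\in p^{c-1}L^\vee$. The pairing $\chi(1+\tr(yb))$ between $p^{c-1}L^\vee/p^cL^\vee$ and $L/pL$ is perfect, so summing over the former group gives $\sum_y\bar u(y)Uf=tf$. Since $u(b)$ and $\bar u(y)$ preserve $|\cdot|_0$ and $|\cdot|_1$, the inequalities follow from (\ref{shift}). The forms $u(b)tf$ are also pairwise orthogonal for the Petersson product, as they transform by distinct characters. Hence, over $\bC$, the operator $U$ is a non-zero multiple of a unitary one.
\end{proof}

\section{Relative spectra of norms}\label{norms}

A lattice norm on a finite-dimensional $\bC_p$-vector space is a norm with an orthonormal basis. Two lattice norms $\nu,\nu'$ have a common orthogonal basis $(e_i)$. Their relative spectrum $\sigma(\nu,\nu')$ is the sequence $\log_p(\nu(e_i)/\nu'(e_i))$, arranged in increasing order. The number of its terms less than $h$ is the least codimension of a subspace on which $\nu'\leq p^{-h}\nu$. This number does not increase on passing to a subspace. We write $\dist_1$ and $\dist_2$ for the $\ell^1$- and $\ell^2$-norms of the relative spectrum.

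We grade $R_k$ by the degree in $z$ of $f/x^k$, which we call the order of $f$; thus $x_J$ has order $|J|$. Let $r(k,h)$ be the dimension of the part of $R_k$ of order less than $h$. For $h\geq1$ we have
\begin{equation}\label{rkh}
r(k,h)\leq h^d/d!+O(h^{d-1}),\quad\text{with equality if }h\leq k,
\end{equation}
because $R_k/x^k$ contains all polynomials in $z$ of degree at most $k$.

Put $\delta_K=(\omega^d)_{X_K}/(\cO(1)^d)_\Fl$. Since $N\geq3$, the group $K/K'$ acts generically freely on $X_{K'}$ for $K'$ open and normal in $K$. Hence $\delta_{K'}=[K:K']\delta_K$ and
\begin{equation}\label{dim}
\dim S_k(K,\chi)=\delta_K\dim R_k+O(k^{d-1}).
\end{equation}
Hirzebruch--Mumford proportionality (see \cite{vdG}) gives $\delta_{\Gamma_0(p)}=\delta$.

\begin{prop}\label{spectrum}
Let $s<s'$ be integers, $K$ a compact open subgroup preserving $|\cdot|_s$ and $|\cdot|_{s'}$, and $\chi$ a character of $K$ of finite order. Then $\|\cdot\|_s$ and $\|\cdot\|_{s'}$ are lattice norms on $M_k(K,\chi)$. For a space $E$ of forms, let $\cN(E,h)$ be the number of terms of their relative spectrum on $E$ which are less than $(s'-s)h$. Uniformly in $k$ and $h$, we have:
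\begin{enumerate}
\item $\cN(M_k(K,\chi),h)\leq\delta_Kr(k,h)+O(h^{d-1})$ for $h\geq1$;
\item $\cN(S_k(K,\chi),h)=\delta_Kr(k,h)+O(k^{d-1})$ for $k\geq1$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: approximate coordinates.} Fix an integer $m\geq|s|,|s'|$, and take $f$ and $e$ as in Theorem \ref{scholze}. By (\ref{shift}) we have $\|t^mf-x^e\|_{-m}\leq p^{-1}$. There is a Weyl element $w_J\in G(\bZ_p)$ with $w_Jx_{J'}=\pm x_{J\triangle J'}$ for all $J'$. With a suitable sign, $f_J=\pm w_Jt^mf$ satisfies
\[
|f_J-x_J^e|\leq p^{-1}\max_{J'}(p^{-m|J\triangle J'|}|x_{J'}|)^e,
\]
and hence
\begin{equation}\label{approx}
\|f_J-x_J^e\|_i\leq p^{-1-ie|J|}\qquad(i=s,s').
\end{equation}
Choose $K'\subseteq\ker\chi$, open and normal in $K$, which fixes all $f_J$. Put $y_J=p^{-se|J|}f_J$. Then $\max_J|y_J|_s=1$ everywhere, and $\|y_J\|_{s'}\leq p^{-(s'-s)e|J|}$.

As $\omega$ is ample, the reduced ring $M=\bigoplus_kM_k(K')$ is finite over $\bC_p[Y_J]$ through $Y_J\mapsto y_J$. The supremum norm of the reduced affinoid algebra $\hat M=M\otimes_{\bC_p[Y_J]}\bC_p\langle Y_J\rangle$ restricts to $\|\cdot\|_s$ on each $M_k(K')$. Its unit ball is stable under taking homogeneous components, and is finite over $\oc\langle Y_J\rangle$ by the theorem of Grauert--Remmert \cite[\S6.4.1]{BGR}. Therefore $\|\cdot\|_s$ is a lattice norm on $M_k(K')$, and the sum $\bar M$ of the reductions of the spaces $M_{ek}(K')$ is finite over $\Fbar[Y_J]$. Likewise $\|\cdot\|_{s'}$ is a lattice norm.

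\emph{Step 2: the bound at level $K'$.} Let $\bar R$ be the sum of the reductions of the $R_{ek}$ for the Gauss norm of $B_s$. It is a domain, finite over the subring $A$ generated by the reductions of the $p^{-se|J|}x_J^e$. We give these generators degree one and order $|J|$, so that $A$ is a bigraded domain of dimension $d+1$. By (\ref{approx}), each homogeneous relation among them holds among the reductions of the $y_J$. Thus $\bar M$ is a finite $A$-module. Comparing Hilbert polynomials gives $\rk_A\bar M=\delta_{K'}\rk_A\bar R$.

Let $A_{\geq h}$ be the ideal spanned by the elements of order at least $h$. For an $A$-module $F$ graded by degree, put $\ell_F(k,h)=\dim(F/A_{\geq h}F)_k$. The space $(A_{\geq h}\bar M)_k$ has a basis of multiples of monomials of order at least $h$. Lift it to products of monomials in the $y_J$ with forms of norm at most one. The lifts are orthonormal for $\|\cdot\|_s$, and $\|\cdot\|_{s'}\leq p^{-(s'-s)eh}\|\cdot\|_s$ on their span. Hence
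\begin{equation}\label{count}
\cN(M_{ek}(K'),eh)\leq\ell_{\bar M}(k,h).
\end{equation}

For fixed $a,b\geq0$, we have
\begin{equation}\label{small}
0\leq\ell_A(k,h)-\ell_A(k-a,h-b)=O(h^{d-1}).
\end{equation}
Indeed, the part of $A$ of degree $k$ and order $n$ has dimension $O((n+1)^{d-1})$. Moreover, multiplication by the generator of order zero is injective. Its cokernel vanishes in orders $n<k$ and has dimension $O((k+1)^{d-1})$ in degree $k$. This proves (\ref{small}), and the same estimate for $r(k,h)$.

If $0\neq\phi\in A$ has degree $a$ and lowest order $b$, then
\[
\ell_{A/\phi A}(k,h)\leq\ell_A(k,h)-\ell_A(k-a,h-b).
\]
Hence $\ell_F(k,h)=O(h^{d-1})$ for every finite graded torsion module $F$. Taking a graded free submodule of $\bar M$ of full rank, we obtain
\[
\ell_{\bar M}(k,h)\leq\rk_A\bar M\cdot\ell_A(k,h)+O(h^{d-1}).
\]
Taking a bigraded free submodule of $\bar R$ of full rank, we obtain
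\[
\rk_A\bar R\cdot\ell_A(k,h)\leq r(ek,eh)+O(h^{d-1}).
\]
With (\ref{count}), this proves (1) for $M_k(K')$ when $e$ divides $k$.

\emph{Step 3: descent to level $K$.} Put $q=[K:K']$. For each large $k_1$, ampleness gives $\phi_1,\ldots,\phi_q\in M_{k_1}(K')$ such that $\Delta=\det(\gamma\phi_j)_{\gamma\in K/K',\,j}$ vanishes on no component of $X_{K'}$. We fix such a choice for one $k_1$ in each class modulo $e$. Ideals of $\hat M$ are closed, so multiplication by $\Delta$ changes $\|\cdot\|_s$ by a bounded factor, and similarly for $s'$. By Cramer's rule, applied to the $K$-translates of the sum, the map
\[
M_k(K,\chi)^{\oplus q}\to M_{k+k_1}(K'),\qquad(F_j)\mapsto\sum_j\phi_jF_j
\]
changes both norms by factors bounded independently of $k$. Thus
\[
q\,\cN(M_k(K,\chi),h)\leq\cN(M_{k+k_1}(K'),h+O(1)).
\]
Choosing $k_1\equiv-k\bmod e$ proves (1).

\emph{Step 4.} Let $w=w_{\{1,\ldots,g\}}$. Then $\|wF\|_{-i}=p^{igk}\|F\|_i$ in weight $k$, and $w$ exchanges the orders $n$ and $gk-n$ on $R_k$. Apply (1) to $wKw^{-1}$ and the pair $-s'<-s$. It shows that at most $\delta_K(\dim R_k-r(k,h))+O(k^{d-1})$ terms of the original spectrum are at least $(s'-s)h$. All terms lie in $[0,(s'-s)gk]$ by (\ref{shift}). Now (2) follows from (1) and (\ref{dim}).
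\end{proof}

\begin{cor}\label{hodge}
We have $v(c_n(k))\geq H(n)-O(n)$, uniformly for all integers $k\geq0$.
\end{cor}
\begin{proof}
We may assume that there are at least $n$ finite slopes. Let $E$ be a $U$-stable space of dimension $n$ carrying the first $n$ of them. Multiplying by $\tilde x^k$, we view its elements as $\Gamma_0(p)$-invariant sections of $\omega^k$ on some $V_m$. For $s=0,1$ put
\[
\Omega_s=\bigcap_{\gamma\in\Gamma_0(p)}\pHT^{-1}(B_s)\gamma,\qquad\nu_s(F)=\sup_{\Omega_s}|F|_s.
\]
Then $\Omega_1=V_1$ and $\Omega_0u(b)t\subseteq\Omega_1$. As $U$ is invertible on $E$, the elements of $E$ extend $U$-equivariantly to $\Omega_0$. The $\nu_s$ are lattice norms on $E$, being supremum norms of reduced affinoids. Since $\nu_0(UF)\leq p^d\nu_1(F)$, we have
\begin{equation}\label{det}
v(c_n(k))\geq v(\det U|_E)\geq\sum_{i=1}^n\sigma_i(\nu_0,\nu_1)-dn.
\end{equation}

Take $f_J$ and $K'$ as in the preceding proof, for $K=\Gamma_0(p)$ and $(s,s')=(0,1)$. Put $\Phi=\prod_{\gamma\in K/K'}\gamma f_\emptyset$. We have $|\Phi|_s\leq1$, with equality exactly on $\Omega_s$. At level $K'$, the set $\Omega_0$ is the inverse image of the unit polydisc under the finite map $(f_J^{[K:K']}/\Phi)_J$ on the affine variety $\{\Phi\neq0\}$. Hence algebraic sections on this variety are dense in the sections on $\Omega_0$, and by averaging the same holds for $K$-invariant sections.

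Perturb a common orthogonal basis of $E$ slightly. Without changing $\sigma(\nu_0,\nu_1)$, we thereby replace $E$ by a space such that $\Phi^jE$ consists of classical forms of level $K$ for large $j$. By compactness of the Berkovich space of $X_K$, the norms $\|\Phi^jF\|_s$ decrease to $\nu_s(F)$. The convergence is uniform in ratio, as one checks on an orthogonal basis for $\nu_s$, so the relative spectra converge. Proposition \ref{spectrum} (1) and (\ref{rkh}) now give
\[
\#\{i\mid\sigma_i(\nu_0,\nu_1)<h\}\leq\delta h^d/d!+O(h^{d-1}).
\]
Thus $\sigma_i(\nu_0,\nu_1)\geq(d!\,i/\delta)^{1/d}-O(1)$, and we conclude by (\ref{det}).
\end{proof}

\section{Congruences between eigenforms}\label{cong}

In this section we show that eigenforms are not too far from orthogonal. The letter $C$ denotes constants independent of $k$ and of the parameter $Q$ below, which is assumed large.

Let $\cA(Q)$ be the set of formal sums $\Pi=\boxplus_a\pi_a|\det|^{-e_a}$ of total degree at most $2g+1$, with pairwise distinct summands, subject to two conditions. First, $e_a$ lies in the finite set $I=[-g,g]\cap\frac{1}{(2g+1)!}\bZ$. Second, $\pi_a$ is a unitary cuspidal representation of a general linear group over $\bQ$, unramified outside $Np$, of analytic conductor at most $Q$, with central character trivial on $\bR_{>0}$.

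For two such cuspidal representations, let $L(s,\pi\times\tilde\pi')$ be the Rankin--Selberg $L$-function without the factors at $Np\infty$. We use the following facts, for which we refer to \cite{Br}.
\begin{enumerate}
\item[(a)] It is holomorphic except for at most simple poles at $0$ and $1$, and it has a pole at $1$ if and only if $\pi=\pi'$. In a fixed vertical strip and away from the poles, it is at most $(Q(1+|s|))^C$ in absolute value.
\item[(b)] For fixed real $s\geq1$, its value at $s$, or its residue in the case of a pole, is at least $Q^{-C}$ in absolute value.
\end{enumerate}
Here (a) is the convexity bound, and (b) at $s=1$ is the main result of \cite{Br}. The omitted finite factors are bounded above and below at $s=1$ by the known bounds towards the Ramanujan conjecture. For $s>1$, (b) follows from (a) and the Cauchy--Schwarz inequality
\[
2|\log L(s,\pi\times\tilde\pi')|\leq\log L(s,\pi\times\tilde\pi)+\log L(s,\pi'\times\tilde\pi').
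\]

For a prime $\ell\nmid Np$, let $P_{\ell,j}(\Pi)$ be the sum of the $j$-th powers of the Satake parameters of $\Pi$ at $\ell$. Regard the $P_{\ell,j}$ also as variables, and call $\prod\ell_i^{j_i}$ the size of the monomial $\prod P_{\ell_i,j_i}$. Let $\cV(Y)$ be the set of complex linear combinations of monomials of size at most $Y$ whose coefficients have $\ell^1$-norm at most $Y$. We have $\cV(Y)\cV(Y')\subseteq\cV(YY')$. Since $|P_{\ell,j}(\Pi)|\leq\ell^{Cj}$, the elements of $\cV(Y)$ are bounded by $Y^C$ on $\cA(Q)$. For the same reason, the substitution $P_{\ell,j}\mapsto P_{\ell,j}-P_{\ell,j}(\Pi)$ maps $\cV(Y)$ into $\cV(Y^C)$.

\begin{lem}\label{separate}
Let $\cF\subseteq\cA(Q)$ consist of at most $Q$ elements, all of the same degree. For any complex numbers $(\beta_\Pi)_{\Pi\in\cF}$, there exists $\Theta\in\cV(Q^C)$ with $|\sum_\Pi\beta_\Pi\Theta(\Pi)|\geq\max_\Pi|\beta_\Pi|$. In particular, the monomials of size at most $Q^C$ span all functions on $\cF$.
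\end{lem}
\begin{proof}
We use induction on the degree. Degree zero is trivial, as is the case $\beta=0$. Put $e(\Pi)=\max_ae_a$. Let $A$ be a large constant and $X\geq Q$, both chosen below; until then, constants do not depend on them.

Choose $\Pi_0$ maximizing $|\beta_\Pi|Q^{Ae(\Pi)}$, and normalize $\beta_{\Pi_0}=1$. Put $e=e(\Pi_0)$, and let $\rho=\pi|\det|^{-e}$ be a summand of $\Pi_0$. Then $|\beta_\Pi|\leq Q^{2gA}$ for all $\Pi$, and $|\beta_\Pi|\leq Q^{-A/(2g+1)!}$ if $e(\Pi)>e$. Write
\[
D_\Pi(s)=\prod_aL(s-e_a,\pi_a\times\tilde\pi)
=\exp\Bigl(\sum_{\ell,j}\frac{P_{\ell,j}(\Pi)P_{\ell,j}(\tilde\pi)}{j\ell^{js}}\Bigr)=\sum_m\frac{a_m(\Pi)}{m^s}.
\]
Each $a_m$ belongs to $\cV(m^C)$.

Fix $w\in C_c^\infty(\bR_{>0})$ whose Mellin transform $\hat w$ equals $1$ at $1+e$ and vanishes to order at least $2g+1$ at the other points of $I\cup(1+I)$. Put $\Theta_1=X^{-1-e}\sum_mw(m/X)a_m\in\cV(X^C)$. Shifting the contour in the Mellin inversion formula and using (a), we get
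\[
\Theta_1(\Pi)=\mathop{\mathrm{Res}}_{s=1+e}D_\Pi(s)\hat w(s)X^{s-1-e}+O(Q^C/X).
\]
Thus $|\Theta_1(\Pi)|\leq Q^C(\log X)^{2g}$ for all $\Pi$. If $e(\Pi)\leq e$ and $\rho$ is not a summand of $\Pi$, there is no pole, and $\Theta_1(\Pi)=O(Q^C/X)$. For $\Pi_0$ the pole is simple, and $|\Theta_1(\Pi_0)|\geq Q^{-C}$ by (b), once $X$ exceeds a fixed power of $Q$.

Remove $\rho$ from those $\Pi$ which contain it, and apply the induction hypothesis with the coefficients $\beta_\Pi\Theta_1(\Pi)$. After the substitution $P_{\ell,j}\mapsto P_{\ell,j}-P_{\ell,j}(\rho)$, we obtain $\Theta_2\in\cV(Q^C)$ with
\[
\Bigl|\sum_{\Pi\ni\rho}\beta_\Pi\Theta_1(\Pi)\Theta_2(\Pi)\Bigr|\geq Q^{-C}.
\]
The remaining $\Pi$ contribute at most
\[
Q^C\bigl(Q^{-A/(2g+1)!}(\log X)^{2g}+Q^{2gA}/X\bigr).
\]
This is negligible if we first take $A$ large, and then take $X$ to be a large fixed power of $Q$. A suitable multiple $Q^C\Theta_1\Theta_2$ is the required $\Theta$.
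\end{proof}

We also use the transfer of Cai--Friedberg--Kaplan \cite{CFK}, which does not depend on the trace formula. A cuspidal representation $\pi$ of $\Sp_{2g}(\bA)$ unramified outside $Np$ has an automorphic transfer $\Pi$ to $\GL_{2g+1}(\bA)$. It has the expected unramified components outside $Np$ and the expected infinitesimal character, and the twisted $\gamma$-factors of $\pi$ and $\Pi$ agree at every place. These factors are multiplicative \cite{CFK2} and determine supercuspidal supports on general linear groups. Hence, if $\pi_\ell$ has supercuspidal support $(\eta_1,\ldots,\eta_j;\pi_0)$, the support of $\Pi_\ell$ consists of the $\eta_i$, their duals, and a multiset depending only on $\pi_0$.

\begin{prop}\label{orth}
Let $\chi$ be as in Theorem \ref{classical}, and put $E=S_k(K_\chi,\chi)$. There is a lattice norm $\nu'\leq\|\cdot\|_0$ on $E$ which has an orthogonal basis of $U$-eigenvectors and satisfies
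\[
\dist_1(\|\cdot\|_0,\nu')=O(k^{d+1}\log k).
\]
\end{prop}
\begin{proof}
We may assume $k>g$. The spherical Hecke algebras of the $\Sp_{2g}(\bQ_\ell)$, for $\ell\nmid Np$, act semisimply on $E$ and commute with $U$. By Lemma \ref{wild}, we have a decomposition $E=\bigoplus_\xi E_\xi$ into joint eigenspaces for them and $U$. The space $E$ and all these operators are defined over $\bQ(\chi)$.

\emph{The transfers lie in $\cA(k^C)$.} Restricting adelic forms to the cosets of $\Sp_{2g}(\bA)$, we attach to each $\xi$ cuspidal representations $\pi$ with the same Satake parameters. By the theorem of Jacquet--Shalika, their transfers have the same cuspidal support $\Pi_\xi$. Its infinitesimal character is $\{0,\pm(k-1),\ldots,\pm(k-g)\}$. Therefore the summands are distinct, their archimedean conductors are at most $k^C$, and their central characters show that $(2g+1)!\,e_a\in\bZ$. Unitarity of $\pi$ gives $|e_a|\leq g$. For $\ell\mid Np$, the $\pi_\ell$ lie in finitely many Bernstein components independent of $k$. Hence the finite conductors are bounded.

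\emph{Each $\Pi_\xi$ allows boundedly many eigenvalues of $U$.} Write $t^2=pt'$ with $t'\in\Sp_{2g}(\bQ_p)$. Then $p^{2d}U^2$ is the product of the central element $p$ and the operator $\sum_{b\in L/p^2L}u(b)t'$. The first has boundedly many eigenvalues, being $p^{gk}$ times a diamond operator modulo $N$. A non-zero eigenvalue of the second is an eigenvalue of $p^{2d}t'$ on the Siegel Jacquet module of some $\pi_p$. Up to a fixed factor, it is the product of the central characters at $p$ of a part of the supercuspidal support of $\Pi_{\xi,p}$. This leaves at most $2^{2g+1}$ possibilities.

By Lemma \ref{separate} and Lagrange interpolation, the functions on the set of all $\xi$ are spanned by the operators
\[
\Theta=(p^dU)^i\prod P_{\ell,j},\qquad 0\leq i\leq C,\quad m=\prod\ell^j\leq k^C.
\]
Here $P_{\ell,j}$ is viewed as a Hecke operator by the Satake isomorphism. It is a $\bZ[1/\ell]$-linear combination of double cosets of elements $\gamma$ with $\ell^j\gamma$ integral, with denominators at most $\ell^{Cj}$ (see \cite{Gr}). Hence $\Theta$ preserves the unit ball $\Lambda$ of $\|\cdot\|_0$. Moreover, $(pm)^{Ck}\Theta$ is an integral combination of sums of pull-backs by isogenies, so its eigenvalues are algebraic integers (see \cite[Chapter VII]{FC}). Their complex absolute values are at most $\exp(Ck\log k)$.

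For $\mu\geq1$, let $\Xi_\mu=\{\xi\mid\dim E_\xi\geq\mu\}$. Choose $\#\Xi_\mu$ of the operators $\Theta$ such that $\Delta_\mu=\det(\xi(\Theta))_{\xi\in\Xi_\mu,\Theta}$ is non-zero. The set $\Xi_\mu$ is Galois stable over $\bQ(\chi)$, so $\Delta_\mu^2\in\bQ(\chi)$. Clearing denominators and taking the norm to $\bQ$ gives
\begin{equation}\label{height}
v(\Delta_\mu)\leq C\,\#\Xi_\mu\,k\log k.
\end{equation}

Let $\Lambda'\supseteq\Lambda$ be the direct sum of the projections of $\Lambda$ to the $E_\xi$, and let $\nu'$ be its norm. Write $[\Lambda':\Lambda]=\dist_1(\|\cdot\|_0,\nu')$ for the valuation of the determinant of the inclusion. We claim that $[\Lambda':\Lambda]\leq\sum_\mu v(\Delta_\mu)$.

As the residue field is infinite, there is $F\in\Lambda$ all of whose components $F_\xi$ are primitive in $\Lambda'$. Let $W$ be their span. They form a basis of $\Lambda'\cap W$, while $\Lambda\cap W$ contains every $\Theta F$. Thus $[\Lambda'\cap W:\Lambda\cap W]\leq v(\Delta_1)$. The images of $\Lambda$ and $\Lambda'$ in $E/W$ are related as before, with each multiplicity lowered by one. The claim follows by induction. Since $\sum_\mu\#\Xi_\mu=\dim E=O(k^d)$, the proposition follows from (\ref{height}).
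\end{proof}

\section{Slopes}

In this section we prove Theorems \ref{classical} and \ref{main}, in this order. Recall that the lattice norms on a space, with the metric $\dist_2$, satisfy the inequality of Bruhat--Tits (\cite[\S3.2]{BT}; see \cite{Pa} for non-discrete valuations). Namely, any $\nu,\nu'$ have a midpoint $\mu$, their geometric mean in a common orthogonal basis, and for every $\nu''$ we have
\begin{equation}\label{CN}
\dist_2(\nu'',\mu)^2\leq\tfrac12\dist_2(\nu'',\nu)^2+\tfrac12\dist_2(\nu'',\nu')^2-\tfrac14\dist_2(\nu,\nu')^2.
\end{equation}
In particular, $2\,\dist_2(\nu'',\mu)\leq\dist_2(\nu'',\nu)+\dist_2(\nu'',\nu')$.

\begin{prop}\label{NH}
Let $\lambda=(\lambda_i)$ be the increasing sequence of slopes of $U$ on $S_k(K_\chi,\chi)$, and let $\sigma=\sigma(\|\cdot\|_0,\|\cdot\|_1)$ on this space. Then
\[
\sum_i|\lambda_i-\sigma_i|=O(k^{d+8/9}).
\]
\end{prop}
\begin{proof}
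Put $\nu_j(F)=\|U^jF\|_0$ and $a_j=\dist_2(\nu_0,\nu_j)$, so that $\dist_2(\nu_i,\nu_{i+j})=a_j$. By Lemma \ref{wild}, the norms $\nu_1$ and $\nu_2$ differ from $\|\cdot\|_1$ and $\|\cdot\|_2$ by bounded factors. Proposition \ref{spectrum} (2), for the pairs $(0,1)$ and $(0,2)$, therefore gives
\[
a_1^2\asymp k^{d+2},\qquad a_2^2=4a_1^2+O(k^{d+1}).
\]
By (\ref{CN}), the distance from $\nu_j$ to the midpoint of $\nu_{j-1}$ and $\nu_{j+1}$ is $O(a_1k^{-1/2})$. Thus $a_{j+1}-2a_j+a_{j-1}\geq-O(a_1k^{-1/2})$. Summing twice gives
\begin{equation}\label{straight}
a_m/m\geq a_1\bigl(1-O(mk^{-1/2})\bigr).
\end{equation}

Let $\nu'$ be as in Proposition \ref{orth}. Then $\sigma(\nu',\nu'\circ U^m)=m\lambda$. Decreasing one of two norms moves all terms of their relative spectrum in the same direction, by a total equal to the $\dist_1$ of the change. Hence $\sigma(\nu_0,\nu_m)/m$ and $\lambda$ differ by $O(m^{-1}k^{d+1}\log k)$ in the $\ell^1$-norm. The terms of both sequences are $O(k)$, so
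\[
\sum_i\lambda_i^2=a_m^2/m^2+O(m^{-1}k^{d+2}\log k).
\]
Taking $m=\lceil k^{1/4}\rceil$ and using (\ref{straight}), we obtain
\[
\sum_i\lambda_i^2\geq a_1^2-O(k^{d+7/4}\log k).
\]

Put $\sigma'=\sigma(\nu_0,\nu_1)$. The Newton polygon of $U$ lies above its Hodge polygon for $\nu_0$. That is, the partial sums of $\sigma'-\lambda$ are non-positive, and the total sum is zero. By Abel summation, $\sum_i(\sigma_i'-\lambda_i)\lambda_i\geq0$. Therefore
\[
\sum_i(\sigma'_i-\lambda_i)^2\leq a_1^2-\sum_i\lambda_i^2=O(k^{d+7/4}\log k).
\]
Since $\sigma_i'=\sigma_i+O(1)$ and there are $O(k^d)$ terms, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
By Lemma \ref{wild} and Propositions \ref{NH} and \ref{spectrum} (2), it is enough to find the limiting distribution of the order on $R_k$, divided by $k$. As a representation of $\GL_g$, the space $R_k/x^k$ is the sum of the irreducible representations with highest weights $(2m_1,\ldots,2m_g)$, for $k\geq m_1\geq\cdots\geq m_g\geq0$ (see \cite{St}). Such a summand has order $\sum m_i$. By Weyl's dimension formula, the limit is the law of $\sum y_i$ for the density proportional to $\prod_{i<j}|y_i-y_j|$ on $[0,1]^g$. This is the density of the eigenvalues of $Y$.
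\end{proof}

From now on $p$ is odd. We fix a component of $\cW$, identify it with the disc $v(T)>0$, and put $Z=p\bZ_p$. By (\ref{bounded}), the function $\phi_n=p^{dn}c_n$ belongs to $\oc[[T]]$. The positive integral weights in the component are dense in $Z$, so Corollary \ref{hodge} gives
\begin{equation}\label{onZ}
v(\phi_n(s))\geq H(n)-O(n)\qquad(s\in Z).
\end{equation}
The next lemma then proves Theorem \ref{main} (\ref{main-lower}).

\begin{lem}\label{interp}
Let $\phi\in\oc[[T]]$ satisfy $v(\phi)\geq h\geq0$ on $Z$, and let $\epsilon>0$. Then $v(\phi(T))\geq\tau(T)h-O_\epsilon(\log(h+2))$ whenever $v(T)\geq\epsilon$.
\end{lem}
\begin{proof}
Consider the Newton series $\phi=\sum_jb_j\prod_{0\leq i<j}(T-pi)$, and put $j'=jp/(p-1)$. We have $b_j\in\oc$, and $p^jj!\,b_j$ is an integral combination of values of $\phi$ on $Z$. Thus $v(b_j)\geq\max(0,h-j')$.

A disc in $Z$ of measure $\mu$ contains at least $\lfloor j\mu\rfloor$ of the points $pi$ with $0\leq i<j$. Integrating over the radii of the discs around $T$, we get
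\[
\sum_{0\leq i<j}v(T-pi)\geq\tau(T)j'-O(\log(j+2)).
\]
Since $\tau(T)\leq1$ and $\tau(T)$ is bounded below in terms of $\epsilon$, each term of the series satisfies the required bound.
\end{proof}

Put $v_0=1/(p-1)$ and $\eta(n)=n^{1+8/(9d)}$.

\begin{lem}\label{good}
There is an increasing sequence of integers $n$, with consecutive ratios tending to $1$, for each of which there is a point $T_n$ with
\[
v(T_n)=v_0,\qquad v(\phi_n(T_n))\leq H(n)/p+O(\eta(n)).
\]
\end{lem}
\begin{proof}
Take $\chi$ of order $p$. Then $K_\chi=\Gamma_0(p^2)$ and $\delta_{K_\chi}=p^d\delta$. Let $k$ run through the class modulo $p-1$ for which the weight $\kappa_k:a\mapsto\chi(a)a^k$ lies in our component. We have $v(T(\kappa_k))=v_0$ and $\tau(\kappa_k)=1/p$. Put $M_k=p^d\delta k^{d+1}/(d+1)!$. By Lemma \ref{embed}, Propositions \ref{NH} and \ref{spectrum} (2), and (\ref{rkh}),
\[
\max_n\bigl(nk-v(c_n(\kappa_k))\bigr)=\sum_i\max(0,k-\lambda_i(\kappa_k))\geq M_k-O(k^{d+8/9}).
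\]
Let $n$ attain the maximum, and write $n=y\delta(pk)^d/d!$. Then
\[
nk-H(n)/p=M_k\bigl((d+1)y-d\,y^{1+1/d}\bigr)\leq M_k,
\]
with equality only for $y=1$. Theorem \ref{main} (\ref{main-lower}) holds uniformly at the points $\kappa_k$, so it forces $y\to1$ as $k\to\infty$. Moreover,
\[
v(c_n(\kappa_k))\leq nk-M_k+O(k^{d+8/9})\leq H(n)/p+O(\eta(n)).
\]
The integers $n$ obtained in this way form the required sequence.
\end{proof}

We call these integers good.

\begin{prop}\label{zeros}
Let $n$ be good and $\epsilon>0$. Then $\phi_n$ has $O_\epsilon(n^2)$ zeros with $v(\zeta)\geq\epsilon$. If $v(T)\geq\epsilon$ and $v(T-\zeta)\leq(\log n)^2$ for all of them, then
\[
v(\phi_n(T))\leq(\tau(T)+o(1))H(n),
\]
uniformly in $T$ as $n\to\infty$.
\end{prop}
\begin{proof}
Write $H=H(n)$, $\eta=\eta(n)$ and $\rho=(\log n)^2$. The function $\phi_n$ is non-zero and bounded by one. The Poisson--Jensen formula gives
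\[
v(\phi_n(T))=a+\sum_\zeta v(T-\zeta),\qquad a\geq0,
\]
where $\zeta$ runs through the zeros with multiplicity. By Lemma \ref{good},
\begin{equation}\label{gauss}
pa+\sum_\zeta p\min(v_0,v(\zeta))\leq H+O(\eta).
\end{equation}
This implies the bound on the number of zeros.

\emph{Most zeros are close to $Z$.} Put
\[
D(\zeta)=p\min(v_0,v(\zeta))-\int_Zv(s-\zeta)\,ds.
\]
If $v(\zeta)<1$, then $D(\zeta)\geq v(\zeta)/(p-1)$. If $v(\zeta)\geq1$, let $\zeta'$ be a nearest point of $Z$. Then $v(s-\zeta)=\min(v(s-\zeta'),v(\zeta-\zeta'))$ for $s\in Z$, and
\[
D(\zeta)=\int_Z|v(s-\zeta')-v(s-\zeta)|\,ds.
\]
In particular, $D(\zeta)\geq p^{-m}$ if $v(\zeta-\zeta')\leq m$, for any integer $m\geq1$. Subtracting the integral of (\ref{onZ}) from (\ref{gauss}) gives
\begin{equation}\label{defect}
(p-1)a+\sum_\zeta D(\zeta)=O(\eta).
\end{equation}

\emph{The points $\zeta'$ are equidistributed in $Z$.} Since $D\geq0$, the inequality (\ref{gauss}) shows that the mean of $v(\phi_n)$ on $Z$ is at most $H+O(\eta)$. With (\ref{onZ}), this gives $\int_Z|v(\phi_n)-H|=O(\eta)$. By (\ref{defect}), the function $\psi(s)=\sum_{v(\zeta)\geq1}v(s-\zeta')$ also satisfies $\int_Z|\psi-H|=O(\eta)$.

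Let $Z=Z_1\supset Z_2\supset\cdots$, where $Z_j$ is a coset of $p^j\bZ_p$, and let $q_j$ be the number of $\zeta'$ in $Z_j$. The mean of $\psi$ on $Z_j$ is $H+O(p^j\eta)$. On the other hand, the mean of $v(s-\zeta')$ on $Z_j$ is $j+1/(p-1)$ if $\zeta'\in Z_j$, and $j-1$ if $\zeta'\in Z_{j-1}\setminus Z_j$. Hence the mean of $\psi$ on $Z_1$ is $pq_1/(p-1)$, and the means on $Z_j$ and $Z_{j-1}$ differ by $(pq_j-q_{j-1})/(p-1)$. By induction,
\begin{equation}\label{equi}
q_m=(p-1)p^{-m}H+O(p^m\eta).
\end{equation}

\emph{The value at $T$.} Choose $m$ with $p^m\asymp n^{1/(20d)}$. By (\ref{defect}), the term $a$ and the zeros with $v(\zeta)<1$ contribute $O_\epsilon(\rho\eta)$ to $v(\phi_n(T))$. Indeed, those with $v(\zeta)<\epsilon$ contribute $v(\zeta)$ each, and there are $O_\epsilon(\eta)$ others. The zeros with $v(\zeta)\geq1$ and $v(\zeta-\zeta')\leq m$ contribute $O(\rho p^m\eta)$. Each remaining zero contributes $v(T-\zeta')$ if this is less than $m$, and at most $\rho$ otherwise. Summing (\ref{equi}) over the cosets of $p^m\bZ_p$, we obtain
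\[
v(\phi_n(T))\leq\frac{p-1}{p}H\int_Z\min(m,v(T-s))\,ds+O_\epsilon\bigl(\rho\,(p^{-m}H+p^{2m}\eta)\bigr).
\]
The first term is at most $\tau(T)H$. The second is $o(H)$, because $\eta/H\asymp n^{-1/(9d)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (\ref{main-weyl}) and (\ref{main-int})]
Fix $\epsilon>0$. For each good $n$, Proposition \ref{zeros} excludes $O_\epsilon(n^2)$ discs of radius $p^{-(\log n)^2}$ from the region $v(T)\geq\epsilon$. The series $\sum_nn^2p^{-\alpha(\log n)^2}$ converges for every $\alpha>0$. Thus the points lying in infinitely many of these discs form a set of Hausdorff dimension zero. So does the union of these sets over $\epsilon=1,1/2,1/3,\ldots$ and over the components of $\cW$.

Let $\kappa$ be outside this union. Its Newton polygon is at least $\tau(\kappa)H(n)-O(n)$ for all $n$, and at most $(\tau(\kappa)+o(1))H(n)$ for good $n$. It is convex, and consecutive good integers have ratio tending to $1$, so it is asymptotic to $\tau(\kappa)H(n)$. Comparing $\lambda_n(\kappa)$ with the slopes of the chords over $[(1-\theta)n,n]$ and $[n,(1+\theta)n]$, for small $\theta>0$, we get $\lambda_n(\kappa)\sim\tau(\kappa)H'(n)$. This proves (\ref{main-weyl}).

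These estimates are uniform on $Z$. Hence, for large $n_0$, the inequality in (\ref{main-int}) holds for $k$ provided $T(k)$ avoids the discs attached to the good $n$ with $n_0/2\leq n\leq2k^{1/4}$. Each such disc contains $T(k)$ for $O(1+Yp^{-(\log n)^2})$ positive integers $k\leq Y$. The number of exceptional $k\leq Y$ is therefore
\[
O\Bigl(Y^{3/4}+Y\sum_{n\geq n_0/2}n^2p^{-(\log n)^2}\Bigr),
\]
and (\ref{main-int}) follows on enlarging $n_0$.
\end{proof}

\begin{rmk}\label{two}
The proof depends on the cancellation of the main terms in (\ref{defect}). For $p=2$, the group $K_\chi$ contains $\Gamma_0(2^c)$ with index $2^{d-g}$. When $g\geq2$, the bound coming from Theorem \ref{classical} then no longer meets that of Corollary \ref{hodge}. This is why we have Theorem \ref{classical} for $p=2$, but not Theorem \ref{main}.
\end{rmk}

\end{document}
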